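# Convergence of multiphase-field models to mean curvature flow for general potentials and mobilities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Allen–Cahn systems with finitely many wells converge to multiphase mean curvature flow for as long as the latter has a smooth solution with triple junctions, in every dimension and without assuming convergence of the energies at positive times. For the vectorial Allen–Cahn equation, the only structural hypothesis is a no-wetting condition on the surface tensions. The theorem also covers the quasilinear model of Steinbach et al. and shows that it can be calibrated to any such surface tensions and any mobilities. A main step is a weak–strong uniqueness theorem for multiphase mean curvature flow with arbitrary mobilities.

## 1. Introduction

Let $\Omega$ be a flat torus or a smooth bounded domain of dimension $d\ge2$. Let $K$ be a compact convex set with nonempty interior in a Euclidean space. Let $g,h$ be continuous Riemannian metrics on $K$, and let $W:K\to[0,\infty)$ be continuous with exactly $N\ge2$ zeros $\alpha_1,\dots,\alpha_N$. For $u:\Omega\to K$ put
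$$E_\varepsilon(u)=\int_\Omega e_\varepsilon(u)\,dx,\qquad e_\varepsilon(u)=\frac\varepsilon2|\nabla u|_{g(u)}^2+\frac1\varepsilon W(u).$$
We study the gradient flow, with natural boundary conditions,
$$\varepsilon\,h(u)\,\partial_tu=-\frac{\delta E_\varepsilon}{\delta u}.\tag{1}$$
For $g=h=I$ this is the vectorial Allen–Cahn equation. The multiphase-field model of Steinbach et al. [St] lives in the hyperplane $\sum u_i=1$ and has $h=I$ and
$$|\nabla u|_g^2=\sum_{i<j}a_{ij}|u_i\nabla u_j-u_j\nabla u_i|^2 .\tag{2}$$
Garcke, Laux and Poiatti [GLP] recently gave the first existence theory for it, with equal $a_{ij}$.

The purpose of these models is to approximate multiphase mean curvature flow with surface tensions $\sigma_{ij}$ and mobilities $1/m_{ij}$:
$$\begin{aligned} m_{ij}V_{ij}&=-\sigma_{ij}\operatorname{div}_{\Gamma_{ij}}n_{ij}&&\text{on each interface }\Gamma_{ij},\\ \sigma_{ij}n_{ij}+\sigma_{jk}n_{jk}+\sigma_{ki}n_{ki}&=0&&\text{at triple junctions},\end{aligned}\tag{3}$$
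with interfaces orthogonal to $\partial\Omega$. The normal $n_{ij}$ points from phase $i$ to phase $j$, and $V_{ij}$ is the velocity in that direction. This limit was derived formally by Bronsard and Reitich [BR] and, for (2), by Garcke, Nestler and Stoth [GNS1].

**Previous results.** The scalar case is classical (see [I]); for systems with two wells see [Mo]. With triple junctions, the rigorous results I know concern $g=h=I$.

- Laux and Simon [LS], and Steinke [Ste], prove convergence to weak solutions, *assuming* that the energies converge.
- Fischer and Marveggio [FM] prove convergence, with a rate, to smooth planar networks and to double bubbles in $\mathbb R^3$. They need equal surface tensions and specially constructed potentials. Their class contains no $C^2$ potential with nondegenerate wells.
- Laux and Takasao [LT] prove global convergence to a Brakke flow for a special $\varepsilon$-dependent, weakly coupled potential with equal surface tensions.
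- Dai, Fu, Wang and Wang [DFWW], extending Bethuel [Be], treat general potentials for $d=2$. They obtain an evolution law for the limiting energy, in which equipartition may fail. They do not identify the motion of the phases.

Weak–strong uniqueness for (3) is known when $m_{ij}=\sigma_{ij}$, for planar networks [FHLS] and double bubbles in $\mathbb R^3$ [HL1]; see also [HL2].

**What is new.** We prove convergence for general fixed potentials, unequal surface tensions, arbitrary mobilities, quasilinear energies and all dimensions. The proof uses the relative entropy of [FHLS, HL2] and two new ingredients.

1. Instead of proving equipartition, we show that every error caused by its failure is bounded *linearly* by the excess energy, up to a fraction of the dissipation (Section 4).
2. For general mobilities, gradient-flow calibrations in the sense of [FHLS] need not exist. We use weaker ones and control the resulting error at the junctions by a Jacobian cancellation in space-time (Section 6).

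We obtain no rate and do not treat quadruple points. After the first singularity we show only that the limit is a dissipative solution (Definition 3).

## 2. Results

**Surface tensions and mobilities.** For an $H^1$ curve $v$ in $K$ let $\mathcal A(v)=\int\frac12|v'|_g^2+W(v)$. A *connection* from $i$ to $j$ is such a curve, on any compact interval, from $\alpha_i$ to $\alpha_j$. Let $d_W$ be the distance on $K$ with line element $\sqrt{2W}\,|dv|_g$. Then
$$\sigma_{ij}:=d_W(\alpha_i,\alpha_j)=\inf\{\mathcal A(v):v\text{ a connection from $i$ to $j$}\}.$$
The mobilities are defined by the following hypothesis.

**(M)** Either $h=g$, and then $m_{ij}:=\sigma_{ij}$. Or, for all $i<j$, there are $\phi_{ij}\in C^1(K)$ and $c>0$ such that every connection from $i$ to $j$ satisfies
$$\mathcal A(v)\ge\sigma_{ij}+c\int|v'-\nabla^h\phi_{ij}(v)|_h^2,\tag{4}$$
and then $m_{ij}=m_{ji}:=\phi_{ij}(\alpha_j)-\phi_{ij}(\alpha_i)$.

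Under (4), minimizing sequences satisfy $\int|v'|_h^2\to m_{ij}$ and $\int|v'|_g^2\to\sigma_{ij}$. Hence $m_{ij}>0$.

**Regular flows.** Let $w_1,w_2,w_3\in\mathbb R^2$ be the vertices of an equilateral triangle of side $1$ centred at $0$. Put
$$S_i=\{y\in\mathbb R^2:w_i\cdot y<w_j\cdot y\ \text{ for }j\ne i\},\qquad e_{ij}=w_i-w_j.$$
The $S_i$ are $120^\circ$ sectors, and $e_{ij}$ is the unit normal from $S_i$ to $S_j$.

A partition of $\Omega$ into $N$ phases is *regular* if $\overline\Omega$ is covered by smooth charts in which it consists of one phase, of two phases $\{\pm y_1>0\}$, or of three phases $S_k\times\mathbb R^{d-2}$. In boundary charts $\Omega=\{y_d>0\}$, and the third type is allowed there only if $d\ge3$. Charts need not preserve angles.

Let $\mathcal Q=\overline\Omega\times[0,T]$. A *regular flow* $\bar\chi=(\bar\chi_1,\dots,\bar\chi_N)$ is a solution of (3) obtained by transporting a regular partition by diffeomorphisms $\Phi_t$ of $\overline\Omega$ that are smooth on $\mathcal Q$, with $\Phi_0=\mathrm{id}$. For local existence of classical flows see [BR, DGK]. We write $E(\chi)=\sum_{i<j}\sigma_{ij}\mathcal H^{d-1}(I_{ij})$ for the energy of a partition with interfaces $I_{ij}$.

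The no-wetting hypothesis is a strict paired-calibration condition, as in [LM].

**(S)** $\sigma_{ij}<\sigma_{ik}+\sigma_{kj}$ for distinct $i,j,k$. Moreover, if $i,j,k$ meet at a junction of $\bar\chi$, there are $z_1,\dots,z_N\in\mathbb R^2$ such that $|z_a-z_b|\le\sigma_{ab}$ for $a\neq b$, with equality exactly when $a,b\in\{i,j,k\}$.

For $N=3$ this is just the strict triangle inequality. For any $N$ it holds if the $\sigma_{ij}$ are the edge lengths of a nondegenerate simplex, as assumed in [FHLS]: project the simplex onto the plane of the face $ijk$.

**Solutions of (1).** Let $\mathcal X$ be the set of smooth fields $X:\mathcal Q\to\mathbb R^d$ tangent to $\partial\Omega$. Fix $C_0$ with $h(p)\le C_0\,g(p')$ for all $p,p'\in K$.

**Definition 1.** A map $u\in L^\infty(0,T;H^1(\Omega;K))\cap H^1(0,T;L^2)$ is a *variational solution* of (1) if there is a positive semidefinite $d\times d$ matrix measure $R$ on $\mathcal Q$ with the following property. Put
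$$A=\varepsilon\,\big(g(\partial_au,\partial_bu)\big)_{a,b\le d}\,dx\,dt,\qquad \mu=e_\varepsilon(u)\,dx\,dt+\tfrac12\operatorname{tr}R,\qquad \mathsf T=\mu I-A-R.$$
Then for all $X\in\mathcal X$ and all nonincreasing $\theta\in C^1([0,T])$ with $\theta(T)=0$,
$$\begin{aligned}-\int\theta'\,d\mu&+\frac\varepsilon2\int\theta\big(|\partial_tu|_h^2-|X\cdot\nabla u|_h^2\big)\,dx\,dt\\ &\le\theta(0)E_\varepsilon(u(0))+\int\theta\,\nabla X:d\mathsf T+C_0\int\theta|X|^2\,d\operatorname{tr}R .\end{aligned}\tag{5}$$

Strong solutions with values in $K$ satisfy (5) with $R=0$. This follows from Young's inequality and the identities
$$\tfrac{d}{dt}E_\varepsilon=-\varepsilon\int|\partial_tu|_h^2,\qquad \int\mathsf T:\nabla X=\varepsilon\int h(\partial_tu,X\cdot\nabla u).$$
We show in Section 3 that all limits of the minimizing movement scheme are variational solutions. So variational solutions always exist, and they include the weak solutions of [GLP].

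**Theorem A (sharp-interface limit).** *Assume (M), and let $\bar\chi$ be a regular flow on $[0,T]$ satisfying (S). Let $u_\varepsilon$ be variational solutions with*
$$u_\varepsilon(0)\to\sum_i\alpha_i\bar\chi_i(0)\ \text{ in }L^1,\qquad E_\varepsilon(u_\varepsilon(0))\to E(\bar\chi(0)).$$
*Then $u_\varepsilon\to\sum_i\alpha_i\bar\chi_i$ in $C([0,T];L^1(\Omega))$. Moreover, $\varepsilon|\nabla u_\varepsilon|_g^2$ and $2W(u_\varepsilon)/\varepsilon$ both converge, as measures on $\mathcal Q$, to $\sum_{i<j}\sigma_{ij}\mathcal H^{d-1}|_{\Gamma_{ij}(t)}\,dt$.*

For example, consider $\partial_tu=\Delta u-\varepsilon^{-2}DW(u)$ with uniformly bounded data. Let $W\in C^2(\mathbb R^n;[0,\infty))$ have finitely many zeros and satisfy $DW(u)\cdot u\ge0$ for large $|u|$. By the maximum principle we may take $K$ to be a large ball, and (M) is automatic. No symmetry, uniqueness or nondegeneracy of the heteroclinic connections is needed.

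When $h\ne g$, hypothesis (M) holds in the two standard situations.

**Proposition 2.**

*(a) Let $W,g\in C^3$, let $h$ be Lipschitz, and let $\sigma$ satisfy the strict triangle inequality. Suppose the wells are interior points of $K$ with $D^2W(\alpha_i)>0$. Suppose each minimizing heteroclinic $q_{ij}:\mathbb R\to K$ is unique up to translation and lies in the interior of $K$, and that the second variation of $\mathcal A$ at $q_{ij}$ has kernel $\mathbb Rq_{ij}'$. Then (M) holds with $m_{ij}=\int|q_{ij}'|_h^2$.*

*(b) Let $\sigma_{ij},m_{ij}>0$ be any symmetric arrays, with $\sigma$ satisfying the strict triangle inequality. Let $K$ be the Gibbs simplex, $h=I$, $g$ as in (2), and let $W$ be the multi-obstacle potential (cf. [GNS2])*
$$W=\sum_{i<j}b_{ij}u_iu_j+L\sum_{i<j<k}u_iu_ju_k,\qquad a_{ij}=\frac{2\sigma_{ij}}{m_{ij}},\quad b_{ij}=\frac{16}{\pi^2}\sigma_{ij}m_{ij}.$$
*For all large $L$, (M) holds, and the model has exactly the prescribed $\sigma_{ij}$ and $m_{ij}$.*

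**Dissipative solutions.** Let $\chi$ be a Caccioppoli partition of $\Omega\times(0,T)$. We use the standard facts on such partitions from [AFP, Ma]. Let $\Sigma_{ij}$ be its reduced interfaces and $\Sigma$ their union. A superscript $t$ denotes the part with times in $(0,t)$. On $\Sigma_{ij}$, $i<j$, let $\mathbf n=(\mathbf n_x,\mathbf n_t)$ be the unit normal from $i$ to $j$. Put
$$\nu=\mathbf n_x/|\mathbf n_x|,\qquad \omega_X=\mathbf n_t+X\cdot\mathbf n_x ,$$
with $\nu$ a fixed unit vector where $\mathbf n_x=0$. Then $|\mathbf n_x|\,d\mathcal H^d=d\mathcal H^{d-1}dt$. For smooth interfaces, $\omega_X=(X\cdot\nu-V)|\mathbf n_x|$.

**Definition 3.** Let $\chi$ be as above, with $\chi\in C([0,T];L^1)$. Let $\lambda\ge0$ be a finite measure on $\mathcal Q$ with time marginal $\Lambda(t)\,dt$, and let $\ell$ be its density with respect to $\mathcal H^d|_\Sigma$. The pair $(\chi,\lambda)$ is a *dissipative solution* of (3) with initial energy $E_0$ if there are $c,C>0$ such that, for every $X\in\mathcal X$ and a.e. $t$,
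$$\begin{aligned}E(\chi(t))+\Lambda(t)&+c\int_{\Sigma^t}\frac{\omega_X^2}{|\mathbf n_x|+\ell}\,d\mathcal H^d\le E_0+C\big(\|\nabla X\|_\infty+\|X\|_\infty^2\big)\int_0^t\Lambda\\ &+\sum_{i<j}\int_{\Sigma_{ij}^t}\Big(\sigma_{ij}|\mathbf n_x|(\operatorname{div}X-\nu\cdot\nabla X\nu)+m_{ij}(X\cdot\nu)\,\omega_X\Big)d\mathcal H^d .\end{aligned}\tag{6}$$

BV solutions are dissipative with $\lambda=0$. To see this, combine their energy inequality $E(\chi(t))+\sum\iint m_{ij}V^2\le E_0$ with the weak form $\sum\iint\sigma_{ij}\operatorname{div}_{I_{ij}}X=-\sum\iint m_{ij}V\,X\cdot\nu$.

**Theorem B (global limit).** *Assume (M). Let $u_\varepsilon$ be variational solutions on an arbitrary interval $[0,T]$ with $E_\varepsilon(u_\varepsilon(0))\to E_0<\infty$. Along a subsequence, $u_\varepsilon\to\sum\alpha_i\chi_i$ in $C([0,T];L^1)$ and*
$$\mu_\varepsilon\rightharpoonup\sum_{i<j}\sigma_{ij}|\mathbf n_x|\,\mathcal H^d|_{\Sigma_{ij}}+\lambda,$$
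*where $(\chi,\lambda)$ is a dissipative solution with initial energy $E_0$.*

**Theorem C (weak–strong uniqueness).** *Let $m_{ij}=m_{ji}>0$ be arbitrary, and let $\bar\chi$ be a regular flow satisfying (S). Every dissipative solution with $\chi(0)=\bar\chi(0)$ and $E_0=E(\bar\chi(0))$ has $\chi=\bar\chi$ and $\lambda=0$.*

## 3. Existence of variational solutions

Fix $\varepsilon$, $u^0\in H^1(\Omega;K)$ and a step $\tau>0$. Put $\|w\|_n^2=\varepsilon\int|w|^2_{h(u^n)}$. For $t\in(n\tau,(n+1)\tau]$ let $\tilde u(t)$ be a measurably selected minimizer of
$$E_\varepsilon(u)+\frac{\|u-u^n\|_n^2}{2(t-n\tau)}\quad\text{over }H^1(\Omega;K).$$
Set $u^{n+1}=\tilde u((n+1)\tau)$ and $v(t)=(\tilde u(t)-u^n)/(t-n\tau)$. Let $\hat u$ be the affine interpolant of the $u^n$.

**Proposition 4.** *As $\tau\to0$, the maps $\hat u$ are precompact in $C([0,T];L^2)$, and every limit is a variational solution.*

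*Proof.* De Giorgi's identity [AGS, Theorem 3.1.4] reads
$$E_\varepsilon(\tilde u(t))+\frac{\|\tilde u(t)-u^n\|_n^2}{2(t-n\tau)}+\frac12\int_{n\tau}^t\|v\|_n^2=E_\varepsilon(u^n).$$
Summing over the steps, with the appropriate norm on each, gives
$$E_\varepsilon(\tilde u(t))+\frac12\int_0^{n\tau}\|\partial_t\hat u\|^2+\frac12\int_0^t\|v\|^2\le E_\varepsilon(u^0).\tag{7}$$
This gives precompactness, and all interpolants have the same $L^2$ limit $u$.

Compose $\tilde u(t)$ with the flow of $X(\cdot,t)$. The constraint is preserved, and a change of variables shows that the energy is differentiable along this variation. By minimality,
$$\int_\Omega\big(e_\varepsilon(\tilde u)I-A(\tilde u)\big):\nabla X=\langle v,X\cdot\nabla\tilde u\rangle_n\ge-\tfrac12\|v\|_n^2-\tfrac12\|X\cdot\nabla\tilde u\|_n^2 .$$
Use this to eliminate $v$ from (7), multiply by $-\theta'(t)$ and integrate.

Let $R$ be a weak limit of $\varepsilon\,g(\tilde u)(\partial_a(\tilde u-u),\partial_b(\tilde u-u))$. Then $A(\tilde u)\rightharpoonup A(u)+R$ and $e_\varepsilon(\tilde u)\rightharpoonup\mu$. Every weak limit of $\frac\varepsilon2|X\cdot\nabla\tilde u|_h^2$ is at most $\frac\varepsilon2|X\cdot\nabla u|_h^2+C_0|X|^2\operatorname{tr}R$. The term with $\partial_t\hat u$ is lower semicontinuous, and (5) follows. ∎

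## 4. Proof of Theorem B

Hypothesis (M) enters only through the following pointwise inequality.

**Lemma 5.** *For $i<j$ there are Lipschitz functions $\psi,\phi$ on $K$ with $\psi(\alpha_j)-\psi(\alpha_i)\ge\sigma_{ij}$ and $\phi(\alpha_j)-\phi(\alpha_i)=m_{ij}$, such that for every $K$-valued $H^1$ map $u$ and all $e,b\in\mathbb R^{d+1}$,*
$$\partial_e\psi(u)+\partial_b\phi(u)\le\frac\varepsilon2|\partial_eu|_g^2+\frac{W(u)}\varepsilon+\varepsilon\, h(\partial_eu,\partial_bu)+C\varepsilon|\partial_bu|_h^2\quad\text{a.e.}\tag{8}$$

*Proof.* If $h=g$, take $\psi=\phi=d_W(\alpha_i,\cdot)$ and expand the square in $\partial_{e+b}\phi(u)\le\frac\varepsilon2|\partial_{e+b}u|_g^2+W(u)/\varepsilon$.

Otherwise let $\phi=\phi_{ij}$ and $\mathsf L(v,v')=\frac12|v'|_g^2+W(v)-c|v'-\nabla^h\phi(v)|_h^2$. Let $\psi(p)$ be the infimum of $\int\mathsf L$ over curves from $\alpha_i$ to $p$. Appending a unit-speed segment gives $\psi(p')\le\psi(p)+C|p-p'|$. Also $\psi(\alpha_i)\le0$, and $\psi(\alpha_j)\ge\sigma_{ij}$ by (4). So $\psi$ is finite and Lipschitz.

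By concatenation, $(\psi\circ v)'\le\mathsf L(v,v')$ along any curve. On lines in the direction $\varepsilon e$ this reads
$$\partial_e\psi(u)\le\frac\varepsilon2|\partial_eu|_g^2+\frac{W(u)}\varepsilon-\frac c\varepsilon|\varepsilon\partial_eu-\nabla^h\phi(u)|_h^2 .$$
Add $\partial_b\phi(u)=\varepsilon h(\partial_eu,\partial_bu)+h(\nabla^h\phi-\varepsilon\partial_eu,\partial_bu)$ and use Young's inequality. ∎

**Step 1: compactness.** Take $X=0$ in (5). The time marginal of $\mu_\varepsilon$ is at most $E_\varepsilon(u_\varepsilon(0))\,dt$, and $\varepsilon\iint|\partial_tu_\varepsilon|^2\le C$. Hence the functions $d_W(\alpha_i,u_\varepsilon)$ are bounded in $L^\infty_tBV_x$, in $C^{1/2}_tL^1_x$ and in $BV(\Omega\times(0,T))$. Also $\sup_t\int W(u_\varepsilon)\to0$. As in [Ba, LS], a subsequence therefore converges in $C([0,T];L^1)$ to $\sum\alpha_i\chi_i$, where $\chi$ is a space-time Caccioppoli partition.

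Let $Z_\varepsilon$ be the symmetric form $Z_\varepsilon(b,b')=\varepsilon h(\partial_bu_\varepsilon,\partial_{b'}u_\varepsilon)\,dx\,dt$ on $\mathbb R^{d+1}$. Pass to weak limits $\mu,A,R,\mathsf T,Z$ on $\mathcal Q$. The measures $A,R,Z$ are positive semidefinite, $\operatorname{tr}(A+R)\le2\mu$, and $Z\le C_0A$ on spatial vectors. Define $\lambda$ as in the theorem.

In Steps 2 and 3 the same letters denote densities with respect to $\mathcal H^d|_\Sigma$ at a typical point of $\Sigma_{ij}$. Thus $\mu=\sigma_{ij}|\mathbf n_x|+\ell$.

**Step 2: the velocity terms.** Pass to the limit in (8) in distributions and take densities. Do this first for a countable dense set of $e\in\mathbb R^d$ and $b\in\mathbb R^{d+1}$, and extend to all $e,b$ by continuity. The choice $e=\nu$ gives
$$\tfrac12\big(\operatorname{tr}_{\nu^\perp}A+\operatorname{tr}R\big)+m_{ij}\,b\cdot\mathbf n-Z(\nu,b)\le\ell+CZ(b,b).$$
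Taking $b=0$, and then replacing $b$ by its real multiples, we obtain
$$0\le\operatorname{tr}_{\nu^\perp}A+\operatorname{tr}R\le2\ell,\qquad|m_{ij}\,b\cdot\mathbf n-Z(\nu,b)|\le C\sqrt{\ell\,Z(b,b)} .\tag{9}$$
In particular $\lambda\ge0$.

Let $\hat X=(X,1)$ and $\mathsf D=Z(\hat X,\hat X)$, so that $\hat X\cdot\mathbf n=\omega_X$. By (9), $Z\le C\ell$ on spatial vectors orthogonal to $\nu$. The Cauchy–Schwarz inequality for $Z$ and (9) now give
$$|Z(X,\hat X)-m_{ij}(X\cdot\nu)\omega_X|\le\tfrac14\mathsf D+C|X|^2\ell,\qquad\omega_X^2\le C(|\mathbf n_x|+\ell)\,\mathsf D .\tag{10}$$

**Step 3: the stress.** Apply (5) to $\pm X$ with $X\in C_c^\infty(\Omega\times(0,T))$ and $|X|\le1$. This shows that $\operatorname{div}_x\mathsf T$ is a finite measure.

At $\mathcal H^d$-a.e. $\mathsf z\in\Sigma$, the rescaled measures $r^{-d}\mathsf T(\mathsf z+r\,\cdot)$ converge to $\mathsf T(\mathsf z)\mathcal H^d|_{\mathbf n^\perp}$, and $|\operatorname{div}_x\mathsf T|(B_r(\mathsf z))=O(r^d)$. The divergences of the rescaled measures therefore have local mass $O(r)$. So the limit is divergence free, which means $\mathsf T\mathbf n_x=0$. (For $d=2$ compare the relations in [Be, DFWW].)

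Where $\mathbf n_x\ne0$, the symmetric matrix $\mathsf T$ thus equals its $\nu^\perp$ block, and (9) gives
$$\big|\mathsf T-\sigma_{ij}|\mathbf n_x|(I-\nu\otimes\nu)\big|\le C\ell .\tag{11}$$
Where $\mathbf n_x=0$, (11) holds because $\mu=\ell$.

**Step 4: conclusion.** The parts singular to $\mathcal H^d|_\Sigma$ satisfy $\mu^s=\lambda^s$. Hence
$$|\mathsf T^s|+\operatorname{tr}R^s\le C\lambda^s,\qquad |Z^s(X,\hat X)|\le\tfrac14\mathsf D^s+C|X|^2\lambda^s.$$
The measure $\frac\varepsilon2(|\partial_tu_\varepsilon|_h^2-|X\cdot\nabla u_\varepsilon|_h^2)$ converges to $\frac12\mathsf D-Z(X,\hat X)$. Pass to the limit in (5) and insert (9)–(11). The term $\frac14\int\theta\,d\mathsf D$ remains on the left, and (10) bounds it from below. Since $-\theta'\ge0$ is arbitrary, (6) holds for a.e. $t$. ∎

## 5. Calibrations

Fix a regular flow satisfying (S), with closed interfaces $\Gamma_{ij}(t)$. Put
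$$B=(\partial_t\Phi_t)\circ\Phi_t^{-1}\in\mathcal X,\qquad D_t=\partial_t+B\cdot\nabla,\qquad\delta_{ij}=\min\{1,\operatorname{dist}(x,\Gamma_{ij}(t))\}.$$
Our convention is $\nabla B\,v=(v\cdot\nabla)B$.

Write $y=(y',y'')\in\mathbb R^2\times\mathbb R^{d-2}$. Cover $\overline\Omega$ by finitely many small charts $U=\{|y'|,|y''|<\varrho_U\}$ of the three types, each extendable to a larger one. Boundary charts are restricted to $y_d\ge0$. Choose a subordinate partition of unity $\eta_U$. Transport the charts and the $\eta_U$ by $\Phi_t$. In chart coordinates $\bar\chi$ is then stationary, and $D_t=\partial_t$.

**Lemma 6.** *There are vector fields $\xi_1,\dots,\xi_N$, tangent to $\partial\Omega$, such that $\xi_i$ and $D_t\xi_i$ are Lipschitz, and $C^1$ off the junctions. The fields $\xi_{ij}=(\xi_i-\xi_j)/\sigma_{ij}$ satisfy*
$$\xi_{ij}=n_{ij}\ \text{ on }\Gamma_{ij},\qquad|\xi_{ij}|\le1-c\,\delta_{ij}^2,\tag{12}$$
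$$\big|D_t\xi_{ij}+\nabla B^{\mathsf T}\xi_{ij}-(\xi_{ij}\cdot\nabla B\,\xi_{ij})\xi_{ij}\big|\le C\delta_{ij},\qquad\big|D_t|\xi_{ij}|^2\big|\le C\delta_{ij}^2,\tag{13}$$
$$m_{ij}B\cdot\xi_{ij}+\sigma_{ij}\operatorname{div}\xi_{ij}=\sum_Uf_{ij}^U+O(\delta_{ij}).\tag{14}$$
*The sum is over the junction charts containing phases $i$ and $j$. Each $f^U_{ij}$ is supported in $\operatorname{supp}\eta_U$, is smooth for $y'\neq0$, and satisfies $|f_{ij}^U|+|D_tf_{ij}^U|\le C$. It vanishes when $y'$ lies in a fixed conical neighbourhood of the ray separating $i$ from $j$.*

The terms $f_{ij}^U$ cannot be avoided. Without them, summing (14) cyclically would give $m_{ij}V_{ij}+m_{jk}V_{jk}+m_{ki}V_{ki}=0$ at junctions. The kinematic identity there has $\sigma$ in place of $m$.

*Proof.* In each chart containing phases $i$ and $j$, extend $n_{ij}$ to a smooth unit field $n_{ij}^U$ tangent to $\partial\Omega$. In a boundary chart, take any extension, subtract from its $\partial_{y_d}$-component the value of that component at $(y_1,\dots,y_{d-1},0)$, and normalize. By the right-angle condition this changes nothing on $\Gamma_{ij}$.

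*Local fields.* In each chart we define points $z_a$ and a field $O$ of linear maps into $\mathbb R^d$ of norm at most $1$.

- In a one-phase chart take $z_a=0$ and $O=0$.
- In a chart with two phases $i,j$ take $z_a=\frac12(\sigma_{ja}-\sigma_{ia})\in\mathbb R$ and $Oz=z\,n_{ij}^U$. By the strict triangle inequality, $|z_a-z_b|<\sigma_{ab}$ for $a\neq b$ unless $\{a,b\}=\{i,j\}$.
- In a junction chart take the $z_a$ from (S), translated so that the three points of the phases present have equal norm. For each of the three pairs $\pi=\{i,j\}$, with third phase $k$, let $O_\pi:\mathbb R^2\to\mathbb R^d$ be the isometry sending the Gram–Schmidt basis of $(z_i-z_j,z_j-z_k)$ to that of $(n_{ij}^U,n_{jk}^U)$. Put $O=\sum_\pi\zeta_\pi O_\pi$. Here $\zeta_\pi(y')$ is a smooth $0$-homogeneous partition of unity on $\mathbb R^2\setminus\{0\}$ with $\zeta_\pi=1$ near the ray $\pi$.

In the last case $O_{\{i,j\}}(z_i-z_j)=\sigma_{ij}n_{ij}^U$. By the angle condition in (3), the three maps $O_\pi$ agree on $\{y'=0\}$ at all times. Hence $O$ and $D_tO$ are Lipschitz.

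Let $d_a$ be the distance to phase $a$ in chart coordinates if $a$ is present, and $d_a=0$ otherwise. For small $\gamma>0$ define
$$\xi_a^U=(1-\gamma d_a^2)\,Oz_a,\qquad\xi_a=\sum_U\eta_U\xi_a^U .$$
The model phases are convex, so $d_a^2\in C^{1,1}$. This gives the stated regularity.

*Proof of (12).* Suppose $i$ and $j$ are both present in $U$. Then $z_i\cdot(z_i-z_j)=z_j\cdot(z_j-z_i)=\sigma_{ij}^2/2$. Hence $|\xi_i^U-\xi_j^U|\le\sigma_{ij}(1-c(d_i^2+d_j^2))$, and $d_i+d_j\simeq\delta_{ij}$. On $\Gamma_{ij}$ we have $\xi_i^U-\xi_j^U=\sigma_{ij}n_{ij}$. For all other pairs $|\xi_i^U-\xi_j^U|\le(1-c)\sigma_{ij}$. Taking convex combinations proves (12).

*Proof of (13).* The first expression is Lipschitz. It vanishes on $\Gamma_{ij}$ by the evolution law for the normal of a transported hypersurface.

For the remaining claims we need only consider points where $\delta_{ij}$ is small. There every active chart contains both phases, and
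$$\xi_{ij}=\sum_\beta\eta_\beta v_\beta+\rho,\qquad|\rho|+|D_t\rho|\le C\delta_{ij}^2,\quad|\nabla\rho|\le C\delta_{ij}.$$
The weights $\eta_\beta$ are $\eta_U$ or $\eta_U\zeta_\pi$. They sum to $1$ and satisfy $D_t\eta_\beta=0$. The $v_\beta$ are the smooth unit fields $n_{ij}^U$ or $v_\pi^U=O_\pi(z_i-z_j)/\sigma_{ij}$.

Each $v_\beta$ equals $n_{ij}$ on $\Gamma_{ij}$, except for $v_\pi^U$ with $\pi\ne\{i,j\}$. That field equals $n_{ij}^U$ on $\{y'=0\}$, and $|y'|\le C\delta_{ij}$ on $\operatorname{supp}\zeta_\pi$. So any two active fields satisfy $|v_\beta-v_{\beta'}|+|D_t(v_\beta-v_{\beta'})|\le C\delta_{ij}$. The second estimate in (13) follows from
$$\Big|\sum\eta_\beta v_\beta\Big|^2=1-\frac12\sum\eta_\beta\eta_{\beta'}|v_\beta-v_{\beta'}|^2 .$$

*Proof of (14).* The field $\tilde n=\sum\eta_Un_{ij}^U$ is smooth, equals $n_{ij}$ on $\Gamma_{ij}$, and has $|\tilde n|\le1$. So $\nabla|\tilde n|^2=0$ on $\Gamma_{ij}$, and $\operatorname{div}\tilde n=\operatorname{div}_{\Gamma_{ij}}n_{ij}$ there. By (3), $m_{ij}B\cdot\xi_{ij}+\sigma_{ij}\operatorname{div}\tilde n=O(\delta_{ij})$. Thus (14) holds with
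$$f_{ij}^U=\sigma_{ij}\operatorname{div}\Big(\eta_U\sum_{\pi\ne\{i,j\}}\zeta_\pi\,(v_\pi^U-n_{ij}^U)\Big).$$
The stated properties hold because $v_\pi^U-n_{ij}^U$ is smooth and vanishes on $\{y'=0\}$, while $|\nabla\zeta_\pi|\le C/|y'|$. ∎

## 6. The junction estimate

The terms $f_{ij}^U$ are of order one. Estimating them by Cauchy–Schwarz gives only $\dot{\mathcal E}\lesssim\sqrt{\mathcal E}$ for the relative entropy $\mathcal E$, which does not imply uniqueness. The next lemma recovers a linear bound.

On $\mathbb R^3\ni x=(y,t)$ we use the linear coordinates $p=e_{12}\cdot y$, $q=e_{13}\cdot y$ and $t$. Then $S_1=\{p<0,\,q<0\}$, and the ray between $S_1$ and $S_2$ is $\{p=0,\,q<0\}$. Let $Q_k=\{|p|,|q|,|t|<k\}$. In this section $d_i=\operatorname{dist}(y,S_i)$ for $i\le3$, $d_i=1$ for $i>3$, and $e_{ij}=0$ if $\max(i,j)>3$.

For a Caccioppoli partition $(F_i)_{i\le N}$ of $Q_5$, with interfaces $\Sigma_{ij}$ and normal $\mathbf n$, put
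$$\mathfrak e=\sum_{i<j}(1-e_{ij}\cdot\mathbf n)\,\mathcal H^2|_{\Sigma_{ij}},\qquad\mathrm{Ex}=\mathfrak e(Q_5)+\sum_i\int_{F_i}d_i .$$

**Lemma 7.** *Let $\beta>0$. Let $f$ be compactly supported in $Q_2$, continuous for $y\ne0$, bounded by $1$ and $1$-Lipschitz in $t$. Suppose $f=0$ on $\{|p|\le-\beta q\}$. Then*
$$\Big|\int_{\Sigma_{12}}f\,\mathbf n_t\,d\mathcal H^2\Big|\le C_\beta\,\mathrm{Ex}.$$

No minimality or stationarity is assumed. Steps 2 and 3 adapt the classical Lipschitz approximation (see [Ma, Chapter 23]) to a junction.

*Proof.* Merge the phases $i>3$ into phase $3$. This leaves $\Sigma_{12}$ unchanged and increases $\mathrm{Ex}$ by at most a fixed factor. So we assume $N=3$, and then $1-e_{ij}\cdot\mathbf n=\frac12|\mathbf n-e_{ij}|^2$. Cutting off near the $\mathcal H^2$-null axis, mollifying and halving $\beta$, we may also assume that $f$ is smooth.

**Step 1: two preliminary bounds.** For a ball $B_r\subset Q_5$, the Gauss–Green formula gives
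$$\mathcal H^2(\Sigma\cap B_r)=\mathfrak e(B_r)-\sum_iw_i\cdot D\mathbf 1_{F_i}(B_r)\le\mathfrak e(B_r)+Cr^2.\tag{15}$$
So $\mathcal H^2(\Sigma\cap Q_2)\le C(1+\mathrm{Ex})$, and we may assume that $\mathrm{Ex}$ is small.

Next apply Gauss–Green on $F_i$ to the field $\zeta d_i^2w_i$, where $\zeta$ is a cutoff for $Q_4$ in $Q_5$, and sum over $i$. The bulk terms are at most $C\sum\int_{F_i}d_i$. Since $w_i\cdot e_{ij}=\frac12$, we have on $\Sigma_{ij}$
$$(d_i^2w_i-d_j^2w_j)\cdot\mathbf n\ge(d_i^2+d_j^2)\big(\tfrac14-|\mathbf n-e_{ij}|^2\big).$$
As $|e_{ij}\cdot y|\le d_i+d_j$, we obtain
$$\int_{\Sigma_{ij}\cap Q_4}|e_{ij}\cdot y|^2\,d\mathcal H^2\le C\,\mathrm{Ex}.\tag{16}$$

**Step 2: good points lie on Lipschitz graphs.** Fix a small absolute constant $L>0$, chosen in Step 3. Call $x\in\Sigma\cap Q_4$ *good* if $\mathfrak e(B_r(x))\le\eta r^2$ for all $r\le1$. We claim that, for small $\eta=\eta(L)$, all good $x,x'\in\Sigma_{ij}$ satisfy:

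(i) $F_i$ and $F_j$ each fill at least $\frac14$ of $B_r(x)$ for all $r\le\eta$;

(ii) $|e_{ij}\cdot(x-x')|\le L|x-x'|$ if $|x-x'|\le\eta$.

Consider a sequence of partitions with $\eta\to0$, rescaled about good points by radii $r\le\eta$. By (15) a subsequence converges in $L^1_{\rm loc}(\mathbb R^3)$. The measure $\mathfrak e=\sum_i(\frac12|D\mathbf 1_{F_i}|+w_i\cdot D\mathbf 1_{F_i})$ is lower semicontinuous, so the limit has $\mathfrak e=0$. That is, $\mathbf n=e_{ij}$ on each of its interfaces. Hence $v\cdot D\mathbf 1_{F_i}\ge0$ for all $v\in S_i\times\mathbb R$, and the limit satisfies
$$x\in\operatorname{supp}\mathbf 1_{F_i}\ \Longrightarrow\ x+S_i\times\mathbb R\subset F_i\ \text{ up to a null set}.\tag{17}$$

Suppose (i) fails along such a sequence. The smaller of the two volume fractions tends to $\frac12$ as $r\to0$. Rescale by the first radius at which it equals $\frac14$. In the limit, $0$ lies in the support of both phases. By (17) both fractions in $B_1$ are at least $\frac13$, a contradiction.

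Suppose (ii) fails, and rescale by $|x-x'|$. By (i), the limit points $0$ and $x'$ lie in the support of both phases, and $e_{ij}\cdot x'\ne0$. Say $e_{ij}\cdot x'<0$; the other case is symmetric. Then $S_i\times\mathbb R$ and $x'+S_j\times\mathbb R$ overlap in an open set, contradicting (17). This proves the claim.

Fix $\eta$. By (15) and the Besicovitch covering theorem, the points of $\Sigma\cap Q_4$ that are not good have $\mathcal H^2$-measure at most $C\,\mathrm{Ex}$. By (i), good points of $\Sigma_{ij}$ satisfy $d_i+d_j\le C\,\mathrm{Ex}^{1/4}\le L\eta/2$. So (ii) holds for all pairs of good points.

**Step 3: straightening.** Extend $p$ from the good part of $\Sigma_{12}$, and $q$ from the good part of $\Sigma_{13}$, to $L$-Lipschitz functions $\varphi_1,\varphi_2:\mathbb R^3\to[-L,L]$. Put $\Theta=(p-\varphi_1,\,q-\varphi_2,\,t)$. For small $L$, this map and its inverse $\Psi$ are bi-Lipschitz and close to the identity in $W^{1,\infty}$.

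Bi-Lipschitz maps preserve essential boundaries. So $\Theta(F_1)$ has perimeter at most $C\,\mathrm{Ex}$ inside each of the four boxes $Q_3\cap\{\pm p>0,\pm q>0\}$. It fills more than half of the box $\{p<0,q<0\}$ and less than half of each of the others. By the Poincaré and trace inequalities, its trace from each box differs from the constant $1$, respectively $0$, on a set of measure at most $C\,\mathrm{Ex}$.

Hence, up to measure $C\,\mathrm{Ex}$, the boundary of $\Theta(F_1)$ in $Q_3$ is the union of the half-planes $\{p=0,q<0\}$ and $\{q=0,p<0\}$. The good part of $\Sigma_{12}$ is mapped into $\{p=0\}$, and that of $\Sigma_{13}$ into $\{q=0\}$. Therefore $\Sigma_{12}\cap\Psi(Q_3)$ and $\Sigma_{13}\cap\Psi(Q_3)$ coincide, up to measure $C\,\mathrm{Ex}$, with the images of
$$(p_1,q_1,t)(s,t):=\Psi(0,-s,t)\qquad\text{and}\qquad(p_2,q_2,t)(s,t):=\Psi(-s,0,t),$$
where $(s,t)\in G=(0,3)\times(-3,3)$. Note that
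$$q_1(0,t)=q_2(0,t),\qquad\partial_sq_1\le-\tfrac12 .\tag{18}$$

Tangent planes agree a.e. where two rectifiable sets overlap. On the overlaps we therefore have $|\nabla p_1|\le C|\mathbf n-e_{12}|$ and $|\nabla q_2|\le C|\mathbf n-e_{13}|$. With (16) this gives
$$\|p_1\|_{H^1(G)}^2+\|q_2\|_{H^1(G)}^2\le C\,\mathrm{Ex}.\tag{19}$$
Orient the first image by its normal close to $e_{12}$. Where this orientation is opposite to that of $\Sigma_{12}$ we have $1-e_{12}\cdot\mathbf n\ge1$, so that set has measure at most $\mathrm{Ex}$. By the area formula, with an absolute constant $c_0$,
$$\int_{\Sigma_{12}}f\,\mathbf n_t\,d\mathcal H^2=c_0\int_Gf(p_1,q_1,t)\,dp_1\wedge dq_1+O(\mathrm{Ex}).\tag{20}$$

**Step 4: cancellation.** The factor $dq_1$ in (20) is not small. We use the second interface to replace it by one that is. Extend $p_1,q_1$ to $-3<s<0$ by
$$p_1(s,t)=\zeta(s)\,p_1(-s,t),\qquad q_1(s,t)=q_2(-s,t),$$
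where now $\zeta$ is a cutoff with $\zeta(0)=1$ and $\zeta=0$ for $s\le-2$. By (18) the extensions are Lipschitz. By (19), enlarging the domain in (20) to $G'=(-3,3)^2$ changes the integral by $O(\mathrm{Ex})$.

Let $H(p,q,t)=\int_0^pf(p',q,t)\,dp'$. The function $H(p_1,q_1,t)$ vanishes near $\partial G'$, so $\int_{G'}d[H(p_1,q_1,t)]\wedge dq_1=0$. Therefore
$$\Big|\int_{G'}f\,dp_1\wedge dq_1\Big|\le\int_{G'}|(\partial_tH)(p_1,q_1,t)|\,|\partial_sq_1|\,ds\,dt .$$
We have $|\partial_tH|\le|p|$, so the part $s<0$ is at most $C\,\mathrm{Ex}$ by (19).

For $s>0$, put $M(t)=\sup_{0<s<3}(|p_1|+|q_2|)(s,t)$. The integrand vanishes unless $-\beta q_1<|p_1|$. By (18), $-q_1\ge s/2-M(t)$. So the integrand vanishes unless $s\le C_\beta M(t)$, and it is always at most $CM(t)$. This part is thus bounded by $C_\beta\int M^2\,dt$. By the one-dimensional Sobolev inequality and (19), that is at most $C_\beta\,\mathrm{Ex}$. ∎

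## 7. Proofs of Theorems C and A

Take $X=B$ in (6) and write $\omega=\omega_B$. Let $I_{ij}(t)$ be the interfaces of $\chi(t)$. Define $\vartheta_i$ by
$$\vartheta_i(\Phi_t(x),t)=\frac{\min\{1,\operatorname{dist}(x,\{\bar\chi_i(0)=1\})\}}{\det\nabla\Phi_t(x)} .$$
The relative entropy and the bulk error are
$$\mathcal E(t)=E(\chi(t))+\Lambda(t)-\sum_i\int_\Omega\chi_i\operatorname{div}\xi_i=\Lambda(t)+\sum_{i<j}\sigma_{ij}\int_{I_{ij}(t)}(1-\xi_{ij}\cdot\nu)\,d\mathcal H^{d-1},$$
$$\mathcal V(t)=\sum_i\int_\Omega\chi_i\vartheta_i .$$
By (12),
$$\delta_{ij}^2+|\nu-\xi_{ij}|^2+(1-|\xi_{ij}|^2)\le C(1-\xi_{ij}\cdot\nu).\tag{21}$$

**Step 1: the relative entropy inequality.** Let $\varphi_i$ be bounded functions that are uniformly Lipschitz along almost every trajectory of $B$. The one-dimensional product rule along these trajectories gives
$$\sum_i\int\chi_i\varphi_i\,\Big|_0^t=\sum_i\int_0^t\!\!\int\chi_i(D_t\varphi_i+\varphi_i\operatorname{div}B)-\sum_{i<j}\int_{\Sigma_{ij}^t}(\varphi_i-\varphi_j)\,\omega\,d\mathcal H^d .\tag{22}$$
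For $\varphi_i=\operatorname{div}\xi_i$ we have $D_t\varphi_i+\varphi_i\operatorname{div}B=\operatorname{div}\mathcal L\xi_i$. Here
$$\mathcal L\xi=D_t\xi+(\operatorname{div}B)\xi-\nabla B\,\xi$$
is Lipschitz and tangent to $\partial\Omega$. Apply Gauss–Green to this term and subtract (22) from (6). Since $\sum\int\chi_i\operatorname{div}\xi_i=E_0$ at $t=0$, we get
$$\begin{aligned}\mathcal E(t)+c\int_{\Sigma^t}\frac{\omega^2}{|\mathbf n_x|+\ell}\le{}&C\int_0^t\Lambda+\sum_{i<j}\sigma_{ij}\int_0^t\!\!\int_{I_{ij}}\big(\operatorname{div}B-\nu\cdot\nabla B\nu-\mathcal L\xi_{ij}\cdot\nu\big)\\&+\sum_{i<j}\int_{\Sigma_{ij}^t}\big(m_{ij}B\cdot\nu+\sigma_{ij}\operatorname{div}\xi_{ij}\big)\,\omega .\end{aligned}$$
With $\xi=\xi_{ij}$, the integrand on $I_{ij}$ equals
$$(1-\xi\cdot\nu)\operatorname{div}B-(\nu-\xi)\cdot\nabla B(\nu-\xi)-(D_t\xi+\nabla B^{\mathsf T}\xi)\cdot(\nu-\xi)-\tfrac12D_t|\xi|^2 .$$
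This is $O(1-\xi\cdot\nu)$ by (13), (21) and the identity $\xi\cdot(\nu-\xi)=(1-|\xi|^2)-(1-\xi\cdot\nu)$. Using (14) in the last term, we obtain
$$\mathcal E(t)+c\int_{\Sigma^t}\frac{\omega^2}{|\mathbf n_x|+\ell}\le C\int_0^t\mathcal E+C\sum_{i<j}\int_{\Sigma_{ij}^t}(\delta_{ij}+|\nu-\xi_{ij}|)|\omega|+\sum_{i<j}\sum_U\int_{\Sigma_{ij}^t}f_{ij}^U\,\omega .\tag{23}$$

**Step 2: a short time interval.** Let $t_0$ be maximal such that $\chi=\bar\chi$ on $[0,t_0]$ and $\Lambda=0$ a.e. on $(0,t_0)$. Suppose $t_0<T$. Times before $t_0$ contribute nothing to (23), because $\mathcal E=0$ and $\omega=0$ there. For small $\kappa>0$ put
$$\mathcal M=\operatorname*{ess\,sup}_{(t_0,t_0+\kappa)}\mathcal E+\int_{\Sigma^{t_0+\kappa}}\frac{\omega^2}{|\mathbf n_x|+\ell}.$$
This is finite by (6). Let $t\le t_0+\kappa$. By Cauchy–Schwarz, (21) and $\int_{\Sigma^t}\ell\le\int_0^t\Lambda$,
$$\sum_{i<j}\int_{\Sigma_{ij}^t}(\delta_{ij}+|\nu-\xi_{ij}|)|\omega|\le C\sqrt\kappa\,\mathcal M .\tag{24}$$
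Now apply (22) to $\vartheta_i$. The bulk term vanishes, and $|\vartheta_i-\vartheta_j|\le C\delta_{ij}$. Hence
$$\mathcal V(t)\le C\sqrt\kappa\,\mathcal M .\tag{25}$$

**Step 3: the junction terms.** Fix $U,i,j$. Relabel the phases so that those in $U$ are $1,2,3$ and $(i,j)=(1,2)$. Fix $t\in(t_0,t_0+\kappa)$ with $\mathcal E(t)\le\mathcal M$, and let $r=\kappa^{1/4}$.

Split $f_{12}^U$ with a cutoff $\zeta(y'/r)$, where $\zeta=1$ on the unit disc and $\zeta$ is compactly supported in the disc of radius $2$. The outer part is supported where $\delta_{12}\ge cr$. By (24) it contributes at most $Cr^{-1}\sqrt\kappa\,\mathcal M$.

For the inner part we work in chart coordinates. There, extend $\chi|_{[t_0,t]}$ to be constant in time outside $[t_0,t]$. As $\chi\in C([0,T];L^1)$, this creates no jump in time. Let $(\mathbf n'_y,\mathbf n'_t)$ be the normal in these coordinates, and let $J=|\det\partial x/\partial y|$. Under the change of variables, $\omega\,d\mathcal H^d$ becomes $J\mathbf n_t'\,d\mathcal H^d$, and $|\mathbf n_x|\,d\mathcal H^d$ is comparable to $|\mathbf n'_y|\,d\mathcal H^d$.

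For $a,b\le3$, the direction $\mathbf n_y'/|\mathbf n_y'|$ is a smooth function of $(x,t,\nu)$ that equals $e_{ab}$ when $x\in\Gamma_{ab}$ and $\nu=n_{ab}$. So it differs from $e_{ab}$ by at most $C(\delta_{ab}+|\nu-\xi_{ab}|)$. For the other pairs, $\delta_{ab}\ge c$ in $U$. In both cases (21) gives, on $\Sigma_{ab}$,
$$(|\mathbf n'_y|-e_{ab}\cdot\mathbf n'_y)\,d\mathcal H^d\le C(1-\xi_{ab}\cdot\nu)|\mathbf n_x|\,d\mathcal H^d .\tag{26}$$

For a.e. $y''$, the slice of $\chi$ is a Caccioppoli partition in $y'$ and time. Rescale $y'$ by $r$, and time about $t_0$ by $\kappa$. This gives a partition of $Q_5$, with quantities $\mathfrak e_{y''}$ and $\mathrm{Ex}(y'')$ as in Section 6. The rescaling multiplies the spatial part of $\mathbf n\,d\mathcal H^2$ by $(r\kappa)^{-1}$ and the time part by $r^{-2}$.

Put $\gamma=\kappa/r$. The slicing formula for sets of finite perimeter gives
$$\int\mathfrak e_{y''}(Q_5)\,dy''\le\frac1{r\kappa}\sum_{a<b}\int_{\Sigma_{ab}}\Big(|\mathbf n'_y|-e_{ab}\cdot\mathbf n'_y+\min\Big\{\gamma|\mathbf n'_t|,\frac{\gamma^2|\mathbf n_t'|^2}{|\mathbf n'_y|}\Big\}\Big)d\mathcal H^d,$$
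where the integral is over the chart and times within $5\kappa$ of $t_0$. Treating the cases $\ell\le|\mathbf n_x|$ and $\ell>|\mathbf n_x|$ separately, one finds
$$\min\Big\{\gamma|\omega|,\frac{\gamma^2\omega^2}{|\mathbf n_x|}\Big\}\le\frac{2\gamma^2\omega^2}{|\mathbf n_x|+\ell}+\ell .$$
With (26), the right side above is therefore at most $C(r\kappa)^{-1}(\kappa+\gamma^2)\mathcal M$. The bulk part of $\int\mathrm{Ex}\,dy''$ is at most $Cr^{-3}\sup_{[t_0,t]}\mathcal V$.

Apply Lemma 7 on each slice to the rescaling of $\zeta(y'/r)Jf_{12}^U$. We extend this function constantly in time outside $[t_0,t]$ and cut it off for rescaled times outside $[-1,1]$, where $\mathbf n'_t=0$. Up to a constant factor independent of $\kappa$, it satisfies the hypotheses of the lemma. With (25),
$$\Big|\int_{\Sigma_{12}^t}\zeta(y'/r)\,f_{12}^U\,\omega\Big|\le Cr^2\int\mathrm{Ex}(y'')\,dy''\le C\Big(r+\frac\kappa r+\frac{\sqrt\kappa}r\Big)\mathcal M .$$

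**Step 4: conclusion.** The right side of (23) is thus at most $C\kappa^{1/4}\mathcal M$ for a.e. $t\in(t_0,t_0+\kappa)$, with $C$ independent of $\kappa$. Hence $\mathcal M\le C\kappa^{1/4}\mathcal M$, and $\mathcal M=0$ for small $\kappa$. Then $\Lambda=0$ and, by (25), $\chi=\bar\chi$ up to time $t_0+\kappa$. This contradicts the choice of $t_0$ and proves Theorem C. ∎

**Proof of Theorem A.** By Theorems B and C, every subsequence has a further subsequence with limit $\chi=\bar\chi$ and $\lambda=0$. Then (9), (11) and Step 4 of Section 4 give $R=0$ and $A=\mu\,\nu\otimes\nu$. So $\varepsilon|\nabla u_\varepsilon|_g^2\rightharpoonup\operatorname{tr}A=\mu$, and $2W(u_\varepsilon)/\varepsilon\rightharpoonup2\mu-\operatorname{tr}A=\mu$. ∎

## 8. Proof of Proposition 2

In both parts we construct $\phi$ with $|\nabla\phi|^2\le CW$. Then $\int|v'-\nabla^h\phi(v)|_h^2\le C\mathcal A(v)$. So it suffices to prove (4) for connections with $\mathcal A(v)\le\sigma_{ij}+\delta$, for some fixed $\delta>0$.

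**Part (a).** Write $q=q_{ij}$ and $\sigma=\sigma_{ij}$, and extend connections to $\mathbb R$ by constants.

*Quadratic growth.* Let $\mathcal A(v_k)\to\sigma$, and translate so that $d_W(\alpha_i,v_k(0))=\sigma/2$. The action on each half-line tends to $\sigma/2$. So $v_k$ stays away from $\alpha_j$ on $\mathbb R_-$ and from $\alpha_i$ on $\mathbb R_+$. By the strict triangle inequality it stays away from all other wells. Hence $W(v_k)\simeq|v_k-\alpha_i|^2$ on $\mathbb R_-$ and $W(v_k)\simeq|v_k-\alpha_j|^2$ on $\mathbb R_+$.

It follows that $v_k-q$ is bounded in $H^1(\mathbb R)$. Any weak limit of $v_k$ is a minimizing heteroclinic, hence a translate of $q$. Both terms of the action are lower semicontinuous, so both converge, and the convergence is strong in $H^1$.

The action is $C^2$ near $q$ in $q+H^1$. Its second variation is nonnegative and is a compact perturbation of a coercive form. By the hypothesis on its kernel, it is coercive on the $L^2$-orthogonal complement of $q'$. Taylor expansion at the $L^2$-closest translate of $q$, still called $q$, gives
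$$\mathcal A(v)-\sigma\ge c\|v-q\|_{H^1}^2\qquad\text{whenever }\mathcal A(v)\le\sigma+\delta .\tag{27}$$

*Construction of $\phi$.* We have $|q'|_g^2=2W(q)$ and $|DW|\le C\sqrt W$. The Euler–Lagrange equation therefore gives $|(h(q)q')'|\le C|q'|$.

The function $\beta=d_W(\alpha_i,\cdot)^{1/2}-d_W(\alpha_j,\cdot)^{1/2}$ is Lipschitz, because the wells are nondegenerate. Along the minimizer,
$$(\beta\circ q)'=W(q)\big(d_W(\alpha_i,q)^{-1/2}+d_W(\alpha_j,q)^{-1/2}\big)\ge c|q'| .$$
Hence $\int_s^{s'}|q'|\le C|q(s')-q(s)|$ for $s<s'$.

Prescribe $\phi(q(s))=\int_{-\infty}^s|q'|_h^2$ and $D\phi(q(s))=h(q(s))q'(s)$ on the closure of the orbit, and $\phi=0$, $D\phi=0$ at the other wells. By the two bounds just proved, any points $p,p'$ of this closed set satisfy
$$|D\phi(p')-D\phi(p)|\le C|p'-p|,\qquad|\phi(p')-\phi(p)-D\phi(p)(p'-p)|\le C|p'-p|^2 .$$
Under these conditions Whitney's theorem [Sn, Chapter VI] provides a $C^{1,1}$ extension.

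Now $\nabla^h\phi$ is Lipschitz and vanishes at all wells, so $|\nabla\phi|^2\le CW$. Since $\nabla^h\phi(q)=q'$, we have $\|v'-\nabla^h\phi(v)\|_{L^2}\le C\|v-q\|_{H^1}$. Then (27) gives (4).

**Part (b).** The wells are the vertices of the simplex. Take $(i,j)=(1,2)$ and write $a=a_{12}$, $b=b_{12}$. Put
$$z=\sum_{k\ge3}u_k,\qquad\rho=1-z,\qquad\theta=u_2/\rho,\qquad F(\theta)=\sqrt{(2b/a)\,\theta(1-\theta)} .$$
The edge from $\alpha_1$ to $\alpha_2$ has $d_W$-length $a\int_0^1F=\frac\pi8\sqrt{2ab}$, which is the prescribed $\sigma_{12}$. The same holds for the other edges.

*Connections of small action stay in $\{z\le\frac12\}$.* We claim that for some $\delta>0$ and all large $L$, every connection that reaches $\{z=\frac12\}$ has action greater than $\sigma_{12}+\delta$.

Otherwise there are such connections with $L\to\infty$ and action at most $\sigma_{12}+o(1)$. Parametrize them with constant speed in the metric $d_W$ of the case $L=0$. A subsequence converges uniformly to a path of length at most $\sigma_{12}$. This path lies in the union of the edges, since crossing any small ball off the edges costs at least $c\sqrt L$. It joins $\alpha_1$ to $\alpha_2$ and leaves the edge between them. This contradicts the strict triangle inequality.

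*The estimate in $\{z\le\frac12\}$.* For $k\ge3$,
$$(v_1v_k'-v_kv_1')+(v_2v_k'-v_kv_2')=\rho v_k'+v_kz',$$
and these expressions sum to $z'$. So the terms of $|v'|_g^2$ with indices $1k$ and $2k$ control $\sum_{k\ge3}|v_k'|^2$. Also $v_1v_2'-v_2v_1'=\rho^2\theta'$ and $W\ge(b+Lz)\rho^2\theta(1-\theta)+cz$.

For $L\ge126\,b$ we have $(b+Lz)\rho^6\ge b$ when $z\le\frac12$. Completing the square gives
$$\tfrac12|v'|_g^2+W\ge aF(\theta)\theta'+\tfrac a2\rho^4\big(\theta'-\rho^{-4}F(\theta)\big)^2+cz+c\sum_{k\ge3}|v_k'|^2 .$$
Since $v'=\rho\theta'(\alpha_2-\alpha_1)+O(\sum_{k\ge3}|v_k'|)$, integration yields
$$\mathcal A(v)\ge\sigma_{12}+c\int\Big(|v'-F(\theta)(\alpha_2-\alpha_1)|^2+z\Big).\tag{28}$$
In particular $d_W(\alpha_1,\alpha_2)=\sigma_{12}$.

Let $\tilde\theta=\frac12(1+u_2-u_1)$ and $\phi=2\zeta(z)\int_0^{\tilde\theta}F$. Here $\zeta$ is smooth, $\zeta=1$ on $[0,\frac12]$, and $\zeta=0$ near $1$. Then $\phi\in C^1(K)$ and $|\nabla\phi|^2\le CW$.

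For $z\le\frac12$ we have $\nabla\phi=F(\tilde\theta)(\alpha_2-\alpha_1)$ and $|\tilde\theta-\theta|\le z$. As $F$ is $\frac12$-Hölder, $|F(\tilde\theta)-F(\theta)|^2\le Cz$. So (28) implies (4), and $\phi(\alpha_2)-\phi(\alpha_1)=2\sigma_{12}/a=m_{12}$. ∎

## 9. Weak solutions without a smallness condition

The weak solutions of [GLP] take values in a ball of radius $M$ about the barycentre of the simplex, with $M^2<4/N$. For $N\ge5$ this ball contains no pure phase. Theorem A does not need that restriction. Neither does the existence of weak solutions.

**Proposition 8.** *Let $g$ be given by (2) with equal $a_{ij}$, and let $h=I$. Let $K$ be a ball of any radius about the barycentre in $\{\sum u_i=1\}$. As in [GLP], suppose that $W$ is $C^2$ on this hyperplane and does not increase under radial projection onto $K$. Then every limit in Proposition 4 has $R=0$, solves (1) weakly with test functions in $H^1\cap L^\infty$, and satisfies*
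$$E_\varepsilon(u(t))+\varepsilon\int_0^t\!\!\int|\partial_tu|^2\le E_\varepsilon(u^0).$$

*Proof.* Let $\sqrt N\,s$ be the Euclidean distance to the barycentre. Up to a constant factor,
$$g=|u|^2|du|^2-(u\cdot du)^2=ds^2+s^2(1+N^2s^2)\,g_{S^{N-2}} .$$
The warping function $s\sqrt{1+N^2s^2}$ is convex and has derivative at least $1$. So $g$ is a Cartan–Hadamard metric, and radial projection onto $K$ is $1$-Lipschitz for $g$.

The minimizers $\tilde u$ of Section 3 therefore satisfy the unconstrained Euler–Lagrange equation. Moreover $\mathcal D(u)=\frac\varepsilon2\int|\nabla u|_g^2$ is convex along geodesic homotopies. Testing the equation with $\exp_{\tilde u}^{-1}u\in H^1\cap L^\infty$ gives
$$\int_0^T\mathcal D(\tilde u)\le\int_0^T\mathcal D(u)+C_\varepsilon\big(1+\|v\|_{L^2(\mathcal Q)}\big)\|\tilde u-u\|_{L^2(\mathcal Q)} .$$
Hence $\nabla\tilde u\to\nabla u$ strongly in $L^2$, and $R=0$. The same argument applies to the piecewise constant interpolant, with $\partial_t\hat u$ in place of $v$.

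Both Euler–Lagrange equations now pass to the limit. The second gives (1). Comparing the two shows $v\rightharpoonup\partial_tu$, and (7) gives the energy inequality. ∎
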